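\documentclass{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\FPdim}{\mathrm{FPdim}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\one}{\mathbf 1}
\newcommand{\field}{\Bbbk}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mG}{\mathcal G}
\newcommand{\mI}{\mathcal I}
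\newcommand{\mS}{\mathcal S}
\newcommand{\mT}{\mathcal T}

\begin{document}

\title{A Grothendieck ring with no pivotal categorification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a fusion ring which is the Grothendieck ring of a complex fusion category, but of no pivotal fusion category over any field. The pivotal hypothesis in the categorification problem is therefore a real restriction, even when the associator and the characteristic may vary. The obstruction is a new local criterion: a small pattern of fusion rules forces two simple objects to have opposite Frobenius--Schur indicators. We realize this pattern using $SU(2)_6$, one of its Galois conjugates and an Ising category. An amalgamation theorem for graded extensions then adjoins an invertible object conjugating one of the two objects to the other. The bilinear forms behind the criterion also show that $\mathcal F_{210}$ has no fusion categorification in any characteristic, which answers a question of Liu, Palcoux, Ren and Vercleyen.
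\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A \emph{categorification} of a fusion ring is a fusion category having it as Grothendieck ring \cite{ENO05,EGNO15}. Many tools for deciding whether one exists require a \emph{pivotal structure}, that is, a monoidal isomorphism from the identity functor to the double dual. This is the case for Frobenius--Schur indicators \cite{NS07}, and for the triangular prism equations and their localizations, due to Liu, Palcoux, Ren and Vercleyen \cite{LPRV}. The classifications in ranks three and four \cite{Os15,DPP26} also assume pivotality.

Etingof, Nikshych and Ostrik conjectured that every complex fusion category is pivotal \cite[Conjecture~2.8]{ENO05}. The categorification problem needs much less. To exclude a fusion ring by a pivotal criterion, it would be enough to know that a ring with a categorification also has a pivotal one, possibly with another associator. Our main result is that this weaker statement fails, even if the ground field may change as well.

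\begin{theorem}\label{thm:main}
There is a fusion ring which has a categorification over $\mathbb C$, and in all but finitely many positive characteristics, but has no pivotal categorification over any field.
\end{theorem}

In particular the conjecture is false, and its failure can be visible in the fusion coefficients alone. A proof that a fusion ring has no pivotal or spherical categorification does not, in general, exclude that ring.

\subsection*{General categorification criteria}
Write $\nu(Z)=\pm1$ for the second Frobenius--Schur indicator of a self-dual simple object $Z$. The parity argument of Fuchs, Runkel and Schweigert \cite{FRS02}, in the form given in \cite[\S3.2]{LPRV}, uses fusion rules to force two indicators to be \emph{equal}: if $b'$ has odd multiplicity in some $p\,b\,p^*$, then $\nu(b')=\nu(b)$. On its own this is always consistent with all indicators being $1$.

We prove a criterion that forces two indicators to be \emph{opposite}. Its main hypotheses are the four relations
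\begin{equation}\label{eq:pattern}
 xbx=2b+v+v^*,\qquad yby=2b+u+u^*,\qquad yvy=2v+b',\qquad xux=2u+b'.
\end{equation}
They produce three distinct isotropic lines in the two-dimensional space $\Hom(b',yxbxy)$. The canonical bilinear form on this space must then be alternating, which gives $\nu(b')=-\nu(b)$ (Theorem~\ref{thm:three}). No braiding is needed, and the argument works in every characteristic. A fusion ring meeting the hypotheses of both criteria has no pivotal categorification outside characteristic two (Corollary~\ref{cor:criterion}).

\subsection*{Applications and motivation}
It remains to find a fusion category meeting both sets of hypotheses. We start from the relation $[SU(2)_6]^2=[SO(9)_1]$ in the Witt group \cite[\S6.4]{DMNO13}. Combining it with a Galois conjugate relation gives a modular category $\mA$ of rank $14$ which is equivalent to its own reverse. The equivalence $\phi$ sends an object $b$ of dimension $-2$ to an object $b'$ of dimension $2$. The objects $x,y$ of \eqref{eq:pattern} lie in a $(\mathbb Z/2)^2$-graded extension of $\mA$. We then show that this extension embeds in a fusion category in which $\phi$ becomes conjugation by an invertible object.

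Several ingredients have precedents. A braid-reversing symmetry of the even part of $SU(2)_6$ appears in the work of Fidkowski, Chen and Vishwanath \cite{FCV13}. Galois invariants of Witt square roots of Ising categories were studied in \cite{NRWZ22}. For a fixed associator, pivotality was reduced to explicit equations by Bartlett \cite{Bar16}, and an obstruction theory for graded extensions is developed in \cite{CJN25}. The closest earlier result on fusion rings is Schopieray's example of a categorifiable ring with no pseudo-unitary categorification \cite{Sch22}. That ring does have a spherical categorification.

Theorem~\ref{thm:main} gives a reason to revisit exclusions proved under a pivotal hypothesis. The simple integral fusion ring $\mathcal F_{210}$ was excluded in \cite{LPRV} in characteristic zero, and in positive characteristic among pivotal categories. Whether it has a non-pivotal fusion categorification is asked in \cite[Question~7.7]{LPRV}. For this ring the parity argument removes the hypothesis.

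\begin{theorem}\label{thm:F210}
The fusion ring $\mathcal F_{210}$ has no fusion categorification in any characteristic.
\end{theorem}

\subsection*{Organization and verification}
\S\ref{sec:forms} introduces the bilinear forms and \S\ref{sec:criterion} proves the criterion. \S\ref{sec:modular} constructs $\mA$, its extension and $\phi$. \S\ref{sec:amalgam} proves the amalgamation theorem, and \S\ref{sec:app} deduces Theorems~\ref{thm:main} and~\ref{thm:F210}. The calculations below are done by hand. The obstructing relations are explicit. The finite grading group used in the amalgamation comes from an existence argument, so we do not determine the rank of the ring in Theorem~\ref{thm:main}.

\section{Indicators and the parity argument}\label{sec:forms}

The ground field $\field$ is algebraically closed. This loses no generality, since a categorification of a fusion ring extends to the algebraic closure together with any pivotal structure \cite[Remark~6.5]{LPRV}. We often write tensor products by juxtaposition and direct sums by $+$. The Grothendieck ring of $\mC$ is $\Gr(\mC)$.

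\subsection{Dimensions and indicators}
Let $\mC$ be a fusion category with pivotal structure $a$. The dimension $d$ is a ring homomorphism $\Gr(\mC)\to\field$, and it is nonzero on simple objects \cite[Propositions~4.7.12 and~4.8.4]{EGNO15}. If $Z$ is simple and $\kappa:Z\to Z^*$ is an isomorphism, then $\kappa^*\circ a_Z=\nu(Z)\kappa$, where $\nu(Z)=\pm1$ is the second indicator.

\begin{lemma}\label{lem:dnu}
If $\phi$ is a tensor autoequivalence of $\mC$ and $Z$ is simple and self-dual, then $d(\phi Z)\nu(\phi Z)=d(Z)\nu(Z)$.
\end{lemma}
\begin{proof}
The numbers $d(\phi Z)$ and $\nu(\phi Z)$ are the dimension and indicator of $Z$ for the pivotal structure pulled back along $\phi$. This structure differs from $a$ by a tensor automorphism of the identity. Since $Z\simeq Z^*$, that automorphism acts on $Z$ by a sign. The sign multiplies both $d(Z)$ and $\nu(Z)$.
\end{proof}

\subsection{Forms on multiplicity spaces}
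In the rest of this section and in \S\ref{sec:criterion} we take $\mC$ strictly pivotal, as we may by \cite[Theorem~2.2]{NS07}. Thus $(-)^{**}$ is the identity and $(PQ)^*=Q^*P^*$.

Let $Z,Z'$ be self-dual simple objects, with fixed isomorphisms $\kappa:Z\to Z^*$ and $\kappa':Z'\to Z'^*$. For any object $P$, put
\[
 \kappa_P=\id_P\otimes\kappa\otimes\id_{P^*}:PZP^*\longrightarrow PZ^*P^*=(PZP^*)^*.
\]
Define a bilinear form $\omega_P$ on $H_P=\Hom(Z',PZP^*)$ by $\alpha^*\circ\kappa_P\circ\beta=\omega_P(\alpha,\beta)\,\kappa'$.

\begin{lemma}\label{lem:form}
The form $\omega_P$ has the following properties.
\begin{enumerate}
\item It is nondegenerate, and $\omega_P(\alpha,\beta)=\nu(Z)\nu(Z')\,\omega_P(\beta,\alpha)$.
\item If $t:P\to Q$ is an isomorphism, composition with $t\otimes\id_Z\otimes(t^*)^{-1}$ is an isometry $H_P\to H_Q$.
\item If $P=P_2P_1$ and $U\subset P_1ZP_1^*$ is a simple subobject with $U\not\simeq U^*$, then $\omega_P$ vanishes on the subspace $\Hom(Z',P_2UP_2^*)$.
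\end{enumerate}
\end{lemma}
\begin{proof}
(1) The form is nondegenerate because $\kappa_P$ is invertible and $\mC$ is semisimple. Dualize the defining equation, using $\kappa_P^*=\nu(Z)\kappa_P$ and $\kappa'^*=\nu(Z')\kappa'$, to obtain the symmetry.

(2) If $J=t\otimes\id_Z\otimes(t^*)^{-1}$, then $J^*=t^{-1}\otimes\id_{Z^*}\otimes t^*$. Hence $J^*\circ\kappa_Q\circ J=\kappa_P$.

(3) Let $j$ be the inclusion of $U$. Then $j^*\circ\kappa_{P_1}\circ j:U\to U^*$ is zero. Tensor this equation with $\id_{P_2}$ on the left and $\id_{P_2^*}$ on the right.
\end{proof}

A nondegenerate skew-symmetric form has even dimension outside characteristic two. This gives the parity statement, which for $Z=\one$ is \cite[Theorem~3.4]{LPRV}, after \cite{FRS02}.

\begin{corollary}\label{cor:parity}
Suppose $\operatorname{char}\field\ne2$. If $Z'$ has odd multiplicity in $PZP^*$, then $\nu(Z')=\nu(Z)$.
\end{corollary}

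\section{The three-line criterion}\label{sec:criterion}

\begin{theorem}[Three-line criterion]\label{thm:three}
Let $\mC$ be a pivotal fusion category with simple objects $x,y,b,b',u,v$ such that
\begin{enumerate}
\item $x,y,b,b'$ are self-dual, and $xy$ is simple and isomorphic to $yx$;
\item $b,b',u,u^*,v,v^*$ are pairwise nonisomorphic;
\item the relations \eqref{eq:pattern} hold in $\Gr(\mC)$.
\end{enumerate}
Then $\nu(b')=-\nu(b)$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:form} with $Z=b$, $Z'=b'$ and $P=yx$. Write $H=\Hom(b',yxbx^*y^*)$ and $\omega=\omega_P$.

\emph{Step 1: three isotropic lines.} Dualizing the third relation gives $yv^*y=2v^*+b'$. The object $b'$ does not occur in $yby$. The decomposition $xbx^*=2b+v+v^*$ therefore gives
\[
 H=\ell_v\oplus\ell_{v^*},\qquad \ell_v=\Hom(b',yvy^*),\qquad \ell_{v^*}=\Hom(b',yv^*y^*).
\]
Both summands are lines, and both are isotropic by Lemma~\ref{lem:form}(3).

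Choose an isomorphism $t:xy\to yx$ and an inclusion $j:u\to yby^*$. Put $J=t\otimes\id_b\otimes(t^*)^{-1}$. Let $\ell_u\subset H$ be the image of the line $\Hom(b',xux^*)$ under composition with $J\circ(\id_x\otimes j\otimes\id_{x^*})$. By Lemma~\ref{lem:form}(2) and (3), $\ell_u$ is an isotropic line too.

\emph{Step 2: the lines are distinct.} We use a two-sided version of the one-dimensional trick of \cite[Lemma~6.7]{LPRV}. Let $\pi:xbx^*\to v$ be the projection, and consider
\[
 h=(\id_y\otimes\pi\otimes\id_{y^*})\circ J\circ(\id_x\otimes j\otimes\id_{x^*}):xux^*\longrightarrow yvy^*.
\]
Bend the two outer legs $y$ and $y^*$ of the target. By the zigzag identities, the resulting mate of $h$ is the composite
\[
 y^*x\,u\,x^*y\xrightarrow{\ t_1\otimes\id\otimes t_2\ }x\,y^*uy\,x^*
 \xrightarrow{\ \id\otimes j^\flat\otimes\id\ }x\,b\,x^*\xrightarrow{\ \pi\ }v.
\]
Here $t_1:y^*x\to xy^*$, $t_2:x^*y\to yx^*$ and $j^\flat:y^*uy\to b$ are the mates of $t$, $(t^*)^{-1}$ and $j$, so they are nonzero. By hypothesis (1), $t_1$ and $t_2$ are morphisms between simple objects, hence isomorphisms. The morphism $j^\flat$ is an epimorphism because $b$ is simple. All three arrows are thus epimorphisms, and $h\ne0$.

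The only common constituent of $xux=2u+b'$ and $yvy=2v+b'$ is $b'$. Hence $h$ is nonzero on the summand $b'$, which says that $\ell_u$ has nonzero projection to $\ell_v$. The same argument with $v^*$ in place of $v$ shows that its projection to $\ell_{v^*}$ is nonzero.

\emph{Step 3: the sign.} By Step 2, $\ell_u$ is spanned by $\alpha+\beta$, where $\alpha$ and $\beta$ are basis vectors of $\ell_v$ and $\ell_{v^*}$. Then
\[
 0=\omega(\alpha+\beta,\alpha+\beta)=\bigl(1+\nu(b)\nu(b')\bigr)\,\omega(\alpha,\beta).
\]
Nondegeneracy gives $\omega(\alpha,\beta)\ne0$.
\end{proof}

The hypotheses involve only fusion rules. Together with Corollary~\ref{cor:parity}, the theorem gives the following obstruction.

\begin{corollary}\label{cor:criterion}
Let $R$ be a fusion ring with basis elements $x,y,b,b',u,v$ satisfying the hypotheses of Theorem~\ref{thm:three}. Suppose that $b'$ has odd coefficient in $p\,b\,p^*$ for some basis element $p$. Then $R$ has no pivotal categorification in characteristic different from two.
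\end{corollary}

\section{A modular category equivalent to its reverse}\label{sec:modular}

In this section $\field=\mathbb C$ and $\zeta=\exp(2\pi\mathrm i/32)$.

\subsection{A Witt class of order two}
A braided fusion category is \emph{completely anisotropic} if $\one$ is its only connected \'etale algebra. For $k$ odd modulo $16$, let $\mI_k$ be the braided Ising category whose noninvertible simple object $\sigma$ has twist $\exp(2\pi\mathrm ik/16)$ in the spherical structure with $d(\sigma)=\sqrt2$. These are all the braided Ising categories \cite[Appendix~B]{DGNO10}. The other spherical structure changes the signs of both $d(\sigma)$ and the twist of $\sigma$.

Let $\mB=\mC(\mathfrak{sl}_2,6)$. Its simple objects $V_0,\ldots,V_6$ are self-dual and satisfy
\[
 V_1^3=2V_1+V_3,\qquad V_6V_j=V_{6-j},\qquad \theta(V_j)=\zeta^{j(j+2)},
\]
\[
 d(V_1)=2\cos(\pi/8),\qquad d(V_2)=1+\sqrt2,\qquad d(V_3)=\sqrt2\,d(V_1).
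\]

We use the following facts about the Witt group of nondegenerate braided fusion categories \cite{DMNO13}. The inverse of $[\mC]$ in this group is $[\mC^{\rev}]$.
\begin{itemize}
\item[(W1)] If $B$ is a connected \'etale algebra in a nondegenerate $\mC$, then the category of local $B$-modules is nondegenerate and has class $[\mC]$ \cite[Proposition~5.4]{DMNO13}.
\item[(W2)] Each class contains exactly one completely anisotropic category, up to braided equivalence \cite[Theorem~5.13]{DMNO13}.
\item[(W3)] We have $[\mI_k]=[\mI_1]^k$, $[\mI_1]^{16}=1$ and $[\mB]^2=[\mI_9]$ \cite[\S6.4]{DMNO13}. The last relation comes from the conformal embedding of $\mathfrak{sl}(2)_6\times\mathfrak{sl}(2)_6$ in $\mathfrak{so}(9)_1$.
\end{itemize}

Choose an automorphism $\gamma$ of $\mathbb C$ with $\gamma(\zeta)=\zeta^5$. Then
\[
 \gamma(\sqrt2)=-\sqrt2,\qquad d(V_1)\,\gamma(d(V_1))=4\cos(\pi/8)\cos(5\pi/8)=-\sqrt2.
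\]
Let $\mB'=\gamma(\mB)$ be the Galois conjugate ribbon category, with simple objects again denoted by $V_j$. Put
\[
 \mS=\mB\boxtimes\mB'\boxtimes\mI_1.
\]

\begin{lemma}\label{lem:order2}
We have $[\mS]^2=1$.
\end{lemma}
\begin{proof}
Galois conjugation commutes with Deligne products and Drinfeld centers, so $[\mB']^2=[\gamma(\mI_9)]$. In $\gamma(\mI_9)$ the object $\sigma$ has dimension $-\sqrt2$ and twist $\exp(2\pi\mathrm i\cdot45/16)$. In the positive spherical structure its twist is therefore $-\exp(2\pi\mathrm i\cdot45/16)=\exp(2\pi\mathrm i\cdot5/16)$. Thus $\gamma(\mI_9)\simeq\mI_5$ as braided categories, and $[\mS]^2=[\mI_1]^{9+5+2}=1$.
\end{proof}

\subsection{Simple objects and fusion rules}\label{sub:objects}
Each of the three factors of $\mS$ is graded by parity, the odd simple objects being $V_1,V_3,V_5$ or $\sigma$. Each contains one nontrivial invertible object. Call these $f_1,f_2,f_3$. The object $f_i$ has dimension $1$ and self-braiding $-1$, and its double braiding with a simple object is the sign given by the $i$-th parity. Hence $\one,f_1f_2,f_1f_3,f_2f_3$ span a Tannakian subcategory $\mT\simeq\mathrm{Rep}(K)$, where $K=(\mathbb Z/2)^2$.

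Let $\mE$ be the de-equivariantization of $\mS$ by $\mT$, and let $F:\mS\to\mE$ be the free module functor. We recall its standard properties \cite[\S4]{DGNO10}, \cite[\S3]{DMNO13}. The category $\mE$ is spherical, and $F$ is a surjective central tensor functor preserving dimensions, with
\begin{equation}\label{eq:Hom}
 \Hom(FZ,FZ')\simeq\bigoplus_{g}\Hom(Z,gZ'),
\end{equation}
where $g$ runs over the four simple objects of $\mT$. For $Z$ simple, the constituents of $FZ$ form one $K$-orbit. They therefore have equal dimensions and equal Frobenius--Perron dimensions.

The three parities give $\mE$ a faithful grading by $(\mathbb Z/2)^3/\langle(1,1,1)\rangle\simeq K$. Its trivial component $\mA$ is the category of local modules. Thus $\mA$ is modular, and $F$ preserves twists on objects whose three parities agree. By (W1), $[\mA]=[\mS]$. We call an object of $\mA$ even or odd according to this common parity.

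Write $(i,j,Z)$ for $F(V_i\boxtimes V_j\boxtimes Z)$. By \eqref{eq:Hom}, the following objects are simple:
\begin{gather*}
 x=(1,0,\one),\quad y=(0,1,\one),\quad z=(0,0,\sigma),\quad xy,\quad b=xyz,\\
 x_3=(3,0,\one),\quad y_3=(0,3,\one),\quad X=(2,0,\one),\quad X'=(0,2,\one),\quad f=F(f_1)=F(f_2)=F(f_3).
\end{gather*}
They are self-dual. They commute with every object of $\mE$ up to isomorphism, because $F$ is central.

\begin{lemma}\label{lem:rules}
There are simple objects $u,u',v,v',b'$ of $\mA$ such that $b,b',u,u',v,v'$ are pairwise nonisomorphic and
\[
 (3,1,\sigma)=v+v',\qquad (1,3,\sigma)=u+u',\qquad (3,3,\sigma)=2b'.
\]
They satisfy
\[
 xbx=2b+v+v',\qquad yby=2b+u+u',\qquad yvy=2v+b',\qquad xux=2u+b'.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Hom}, $x_3z=w+w'$ with $w,w'$ simple, and $\FPdim(w)^2=2+\sqrt2$. The object $w^*w$ is a summand of $(x_3z)^2=2(\one+f+X+fX)$. Comparing Frobenius--Perron dimensions shows that it is $\one+X$ or $\one+fX$. Since $y^2=\one+X'$ and $y_3^2=\one+f+X'+fX'$, rigidity shows that $wy$ and $wy_3$ are simple. The same holds for $w'$.

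Put $v=wy$, $v'=w'y$ and $b'=wy_3$. By \eqref{eq:Hom}, the endomorphism algebras of $x_3yz$ and $x_3y_3z$ have dimensions two and four. Both objects have length two, so $v\not\simeq v'$ and $x_3y_3z=2b'$. Now
\[
 xbx=x^3yz=2b+v+v',\qquad yvy=wy^3=2v+b'.
\]
Exchanging the first two factors in this argument gives $u,u'$ and the other two relations. Distinct $\mT$-orbits give no common constituent, by \eqref{eq:Hom}.
\end{proof}

The objects in Lemma~\ref{lem:rules} account for the four $\mT$-orbits of simple objects of $\mS$ with three odd parities. The $32$ simple objects with three even parities form eight free orbits. So $\mA$ has rank $14$. With $\lambda=1+\sqrt2$, its simple objects are those in the table, together with the products of the first four by $f$. Multiplying these four by $f$ preserves both dimensions and changes the sign of the twist.
\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.2}
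\begin{array}{c|cccc|cccc}
 &\one&X&X'&XX'&b&b'&u,u'&v,v'\\\hline
 \FPdim&1&\lambda&\lambda&\lambda^2&2\lambda&2\lambda&\sqrt2\lambda&\sqrt2\lambda\\
 d&1&1+\sqrt2&1-\sqrt2&-1&-2&2&\sqrt2&-\sqrt2\\
 \theta&1&\mathrm i&\mathrm i&-1&\zeta^{20}&\zeta^{28}&-1&1
\end{array}
\end{equation}
For example, $d(b)=(-\sqrt2)\sqrt2$ and $\theta(b)=\zeta^{3+15+2}$. Likewise $2d(b')=\sqrt2\,\gamma(\sqrt2)\,d(b)$ and $\theta(b')=\zeta^{15+75+2}$.

\subsection{The braid-reversing autoequivalence}

\begin{lemma}\label{lem:aniso}
The category $\mA$ is completely anisotropic.
\end{lemma}
\begin{proof}
Let $A$ be a connected \'etale algebra in $\mA$. Let $\Phi:\mA\to\mA_A$ be the free module functor. It is a tensor functor, and
\[
 \dim\Hom(\Phi Z,\Phi Z')=\dim\Hom(Z'^*Z,A).
\]
The pairing $\mu:A\otimes A\to A\to\one$ is nondegenerate \cite[Remark~3.4]{DMNO13} and invariant under the braiding. The balancing identity then gives $\mu\circ(\theta_A\otimes\theta_A)=\mu$. So every constituent of $A$ has twist $\pm1$, which excludes $X,fX,X',fX'$.

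The object $\Phi f$ is invertible, so $f$ occurs at most once in $A$. If it occurred, $\mu$ would be nonzero on $f\otimes f$. This is impossible because the self-braiding of $f$ is $-1$.

We have $X^2=\one+X+fX$, and similarly for $X'$. Hence $\Phi X$, $\Phi X'$ and $\Phi(fX')$ are simple. If $XX'$ or $fXX'$ occurred in $A$, then $\Phi X$ would be isomorphic to $\Phi X'$ or $\Phi(fX')$. The squared norm $|Z|^2=d(Z)d(Z^*)$ is defined without a pivotal structure \cite[\S2.1]{ENO05}, and a tensor functor preserves it whenever the image of $Z$ is simple. We would get $(1+\sqrt2)^2=(1-\sqrt2)^2$. Thus the even part of $A$ is $\one$.

Finally, let $Z$ be simple and odd. Since $Z^*Z$ is even, $\Phi Z$ is simple. Its Frobenius--Perron dimension exceeds $1$, so $\Hom(Z,A)=\Hom(\Phi Z,\one)=0$.
\end{proof}

\begin{proposition}\label{prop:phi}
There is a tensor autoequivalence $\phi$ of $\mA$ with $\phi(b)\simeq b'$.
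\end{proposition}
\begin{proof}
By Lemma~\ref{lem:order2}, $[\mA]=[\mA^{\rev}]$. Both categories are completely anisotropic by Lemma~\ref{lem:aniso}. So (W2) gives a braided equivalence $\phi:\mA\to\mA^{\rev}$, which is in particular a tensor autoequivalence of $\mA$. The Frobenius--Perron dimensions in \eqref{eq:table} show that $\phi(b)$ is $b$ or $b'$.

The twist of $\mA^{\rev}$ is $\theta^{-1}$. Its pullback along $\phi$ is a twist on $\mA$, so it differs from $\theta$ by a tensor automorphism of the identity. As $b$ is self-dual, this gives $\theta(\phi b)^{-1}=\pm\theta(b)$. Since $\theta(b)^2=\mathrm i$, we cannot have $\phi(b)\simeq b$.
\end{proof}

\begin{proposition}\label{prop:pattern}
The objects $x,y,b,b',u,v$ of $\mE$ satisfy the hypotheses of Theorem~\ref{thm:three}.
\end{proposition}
\begin{proof}
The objects $2b'$, $u+u'$ and $v+v'$ are self-dual. In view of Lemma~\ref{lem:rules}, it remains to show that $u$ and $v$ are not self-dual, for then $u'\simeq u^*$ and $v'\simeq v^*$.

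We have $d(b')=-d(b)$. Lemma~\ref{lem:dnu} and Proposition~\ref{prop:phi} therefore give $\nu(b')=-\nu(b)$. Suppose $v$ were self-dual. It occurs once in $xbx^*$, and $b'$ occurs once in $yvy^*$. Corollary~\ref{cor:parity} would give $\nu(b)=\nu(v)=\nu(b')$, a contradiction. The same argument applies to $u$.
\end{proof}

\section{Amalgamation of graded extensions}\label{sec:amalgam}

The relations \eqref{eq:pattern} hold in $\mE$, whereas $\phi$ is defined only on $\mA$. The next result places both in one fusion category.

\begin{theorem}\label{thm:amalgam}
Let $\mE$ be a complex fusion category faithfully graded by a finite group $K$, with trivial component $\mA$. Let $\phi$ be a tensor autoequivalence of $\mA$. Then $\mE$ is equivalent to a fusion subcategory of a fusion category $\mG$ containing an invertible object $s$ such that $sZs^*\simeq\phi(Z)$ for all $Z\in\mA$.
\end{theorem}
\begin{proof}
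Let $Y$ be the classifying space of the Brauer--Picard $3$-group of $\mA$. The groups $\pi_1Y$ and $\pi_2Y$ are finite, $\pi_3Y=\mathbb C^\times$ with trivial action of $\pi_1Y$, and the higher homotopy groups vanish. For a finite group $G$, the $G$-graded extensions of $\mA$ correspond to pointed maps $BG\to Y$. The component of degree $g$ is the invertible bimodule category given by the image of $g$ in $\pi_1Y$. For these facts see \cite[Theorems~1.3, 4.15 and~7.7, and \S7]{ENO10}.

The extension $\mE$ gives a map $BK\to Y$. Let $\mA_\phi$ be $\mA$ with the regular left action and with right action twisted by $\phi$. This invertible bimodule category gives a loop in $Y$. Together they define a pointed map
\[
 \psi:B\Gamma=BK\vee S^1\longrightarrow Y,\qquad \Gamma=K*\mathbb Z.
\]
We show that $\psi$ factors, up to homotopy, through a finite quotient of $\Gamma$.

Let $N$ run over the finite-index normal subgroups of $\Gamma$ contained in the kernels of both $\psi_*:\Gamma\to\pi_1Y$ and the projection $\Gamma\to K$. The kernel of this projection is a finitely generated free group of finite index. So $\Gamma$ is good in the sense of Serre \cite[I, \S2.6, Exercises~1 and~2]{Serre}. This means that the map
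\begin{equation}\label{eq:good}
 \varinjlim_N H^n(\Gamma/N,M)\longrightarrow H^n(\Gamma,M)
\end{equation}
is bijective for every finite $\Gamma$-module $M$ and every $n$. The cohomology of $\Gamma$ commutes with direct limits of coefficients, so the same holds for the group $\mu_\infty$ of all roots of unity. The quotient $\mathbb C^\times/\mu_\infty$ is a rational vector space, and thus has no cohomology in degrees at least two over $\Gamma$ or over a finite group. Hence \eqref{eq:good} is also bijective for $M=\mathbb C^\times$ and $n\ge3$.

Now climb the Postnikov tower of $Y$. The map to the first stage $B\pi_1Y$ factors through $B(\Gamma/N)$. Let $j\in\{2,3\}$, and suppose we have factored the map to stage $j-1$. The obstruction to lifting this factorization lies in $H^{j+1}(\Gamma/N,\pi_jY)$. It vanishes on $\Gamma$, because $\psi$ is a lift there. By the injectivity of \eqref{eq:good}, it vanishes after $N$ is made smaller. Choose a lift. Its pullback to $B\Gamma$ differs from the $j$-th stage of $\psi$ by a class in $H^j(\Gamma,\pi_jY)$. By the surjectivity of \eqref{eq:good}, this class comes from $\Gamma/N$ after $N$ is made smaller again. Correcting the lift by it factors the $j$-th stage of $\psi$. The third stage is $Y$ itself.

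We obtain an extension $\mG$ of $\mA$ graded by $G=\Gamma/N$. The group $K$ embeds in $G$, and the part of $\mG$ graded by $K$ is equivalent to $\mE$. The component indexed by the image of $1\in\mathbb Z$ is $\mA_\phi$. Let $s$ be the object $\one$ of that component, so that $sZ\simeq\phi(Z)s$ for $Z\in\mA$. The object $ss^*$ lies in $\mA$, and $\Hom(Z,ss^*)\simeq\Hom(Zs,s)\simeq\Hom(Z,\one)$ for all $Z\in\mA$. Hence $s$ is invertible.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{A fusion ring with no pivotal categorification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:amalgam} to the extension $\mE$ of \S\ref{sub:objects} and the autoequivalence of Proposition~\ref{prop:phi}. Put $R=\Gr(\mG)$. By construction $R$ is categorifiable over $\mathbb C$.

The entries of the associator of $\mG$, of its inverse and of the duality morphisms generate a finitely generated subring of $\mathbb C$. This ring maps to $\overline{\mathbb F}_p$ for all but finitely many primes $p$. Each such map gives a categorification of $R$ in characteristic $p$.

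By Proposition~\ref{prop:pattern}, the basis elements $x,y,b,b',u,v$ of $R$ satisfy the hypotheses of Theorem~\ref{thm:three}. Moreover $s\,b\,s^*=b'$. Corollary~\ref{cor:criterion} excludes a pivotal categorification in every characteristic other than two.

The basis elements $f$ and $z$ satisfy $fz=z$ and $z^2=1+f$. In any pivotal categorification $d(z)\ne0$, so $d(f)=1$ and $d(z)^2=2$. This excludes characteristic two.
\end{proof}

\begin{remark}
The proof uses only the elements $x,y,b,b',u,v,f,z,s$ and the listed relations among them. It therefore applies to every fusion ring containing this configuration. The subring $\Gr(\mE)$ does have a spherical categorification. By Theorem~\ref{thm:three}, its fusion rules force one of $b,b'$ to have indicator $-1$ in every pivotal categorification.
\end{remark}

\subsection{Fusion ring \texorpdfstring{$\mathcal F_{210}$}{F210}}
The ring $\mathcal F_{210}$ has a self-dual basis $1,a_1,a_2,a_3,c,e_1,e_2$, with Frobenius--Perron dimensions $1,5,5,5,6,7,7$. Put $a=a_1+a_2+a_3$. From the fusion matrices in \cite[\S7.1]{LPRV} we read
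\begin{equation}\label{eq:squares}
\begin{aligned}
 a_1^2&=1+a_1+a_3+e_1+e_2,&\qquad c^2&=1+a+c+e_1+e_2,\\
 a_2^2&=1+a_1+a_2+e_1+e_2,& e_1^2&=1+a+2c+e_1+2e_2,\\
 a_3^2&=1+a_2+a_3+e_1+e_2,& e_2^2&=1+a+2c+2e_1+e_2.
\end{aligned}
\end{equation}
The fusion coefficients $N_{pqr}$ are symmetric and at most $2$. The value $2$ occurs only for triples of the form $(r,e_i,e_i)$, up to order.

By \cite[Theorem~7.2 and Corollary~7.4]{LPRV}, $\mathcal F_{210}$ has no categorification in characteristic zero and no pivotal one in positive characteristic. Theorem~\ref{thm:F210} thus follows from the next two propositions. Both use the canonical monoidal isomorphism $\delta:\id\to(-)^{****}$, which every fusion category has in any characteristic \cite[\S\S7.19 and~7.21]{EGNO15}.

\begin{proposition}
Outside characteristic two, every categorification $\mC$ of $\mathcal F_{210}$ is pivotal.
\end{proposition}
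\begin{proof}
Let $\widetilde\mC$ be the pivotalization of $\mC$ \cite[\S7.21]{EGNO15}. Its objects are the pairs $(Z,\alpha)$ with $\alpha:Z\to Z^{**}$ and $\alpha^{**}\circ\alpha=\delta_Z$. It is a fusion category, with pivotal structure given by $\alpha$. Each simple object of $\mC$ has two lifts $(Z,\pm\alpha)$. They are exchanged by tensoring on either side with $\epsilon=(\one,-1)$.

Choose a lift $\tilde c$ of $c$. By \eqref{eq:squares}, the self-dual object $\tilde c\,\tilde c^*$ contains exactly one lift $r^+$ of each basis element $r$, with multiplicity one. So $r^+$ is self-dual, and $\nu(r^+)=1$ by Corollary~\ref{cor:parity}. The other lift $r^-=\epsilon r^+$ is self-dual with $\nu(r^-)=-1$. As all simple objects are self-dual, $\Gr(\widetilde\mC)$ is commutative. Write
\[
 p^+q^+=\sum_r\bigl(N^+_{pqr}r^++N^-_{pqr}r^-\bigr).
\]
The numbers $N^\pm_{pqr}$ are symmetric in $p,q,r$, and their sum is $N_{pqr}$. If all $N^-_{pqr}$ vanish, the objects $r^+$ span a fusion subcategory equivalent to $\mC$, and $\mC$ is pivotal.

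Let $V^+$ be the span of the $r^+$ in $\Gr(\widetilde\mC)\otimes\mathbb F_2$. By Corollary~\ref{cor:parity}, $r^-$ has even multiplicity in $p^+q^+p^+$. So multiplication by $(p^+)^2$ preserves $V^+$. In particular $(p^+)^2\in V^+$, and $N^-_{ppr}$ is even.

By \eqref{eq:squares}, the span modulo $2$ of the squares of basis elements contains
\[
 a_2+a_3,\qquad a_1+a_3,\qquad e_1+e_2,\qquad a_1+e_1,\qquad a_1+c.
\]
It therefore contains $p+q$ for any two basis elements $p,q\ne1$. It follows that multiplication by $p^++q^+$ preserves $V^+$. Applying it to $q^+$ gives $N^-_{pqr}\equiv N^-_{qqr}\equiv0\pmod2$. Also $N^-_{pqr}=0$ if one index is $1$. Thus all $N^-_{pqr}$ are even. Since $N_{pqr}\le2$, we have $N^+_{pqr}N^-_{pqr}=0$, and only triples $(r,e_i,e_i)$ can have $N^-\ne0$.

Compute the multiplicity of $\epsilon$ in $(c^+)^2(e_i^+)^2=(c^+e_i^+)^2$ in both ways. As $(c^+)^2=\sum_r r^+$, we obtain
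\[
 \sum_rN^-_{re_ie_i}=2\sum_rN^+_{ce_ir}N^-_{ce_ir}=0.\qedhere
\]
\end{proof}

\begin{proposition}
The ring $\mathcal F_{210}$ has no categorification in characteristic two.
\end{proposition}
\begin{proof}
Suppose it has one. Square roots in $\field$ are unique, so each simple object $Z$ has a unique isomorphism $\alpha_Z:Z\to Z^{**}$ with $\alpha_Z^{**}\circ\alpha_Z=\delta_Z$. Its quantum trace $\chi(Z)$ is nonzero \cite[Proposition~4.8.4]{EGNO15}.

For $Z,Z'$ simple, $\alpha_Z\otimes\alpha_{Z'}$ has the form $\bigoplus_W T_W\otimes\alpha_W$, where $T_W$ acts on the multiplicity space of the simple object $W$. Since $\delta$ is natural and monoidal, $T_W^2=\id$. In characteristic two $T_W$ is then unipotent, so its trace is the multiplicity of $W$. Hence $\chi$ is a ring homomorphism $\mathcal F_{210}\to\field$.

The product $\Pi$ of all basis elements satisfies $\Pi^2=175\cdot210\,\Pi$, by the proof of \cite[Proposition~7.3]{LPRV}. So $\chi(\Pi)=0$. This is impossible, since $\chi$ is nonzero on each basis element.
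\end{proof}

The second part of \cite[Question~7.7]{LPRV}, on nonsemisimple finite tensor categories, is not addressed here.

The ring of Theorem~\ref{thm:main} is noncommutative, since $s\,b\,s^*=b'\ne b$. In particular it has no braided categorification.

\begin{question}
Is there a commutative fusion ring which has a categorification but no pivotal one? Does every fusion ring with a braided categorification have a ribbon categorification?
\end{question}

\begin{question}
What is the smallest rank of a categorifiable fusion ring with no pivotal categorification?
\end{question}

\end{document}
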